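\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\newtheorem{setup}[equation]{Setup}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
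\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\D}{\mathsf{D}}
\newcommand{\Dqc}{\mathsf{D}_{\mathrm{qc}}}
\newcommand{\R}{\mathsf{R}}
\newcommand{\LL}{\mathsf{L}}
\newcommand{\Coh}{\mathsf{Coh}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\sHom}{\mathcal{H}om}
\newcommand{\sExt}{\mathcal{E}xt}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\im}{im}

\title{GAGA theorems for pseudoconcave spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove a GAGA theorem for non-compact open subspaces of projective schemes. If the compactly supported cohomology of coherent sheaves is finite-dimensional above degree $r$, then every coherent analytic sheaf satisfying Serre's condition $(S_2)$ with support of pure dimension greater than $2r$ is algebraic. The bound is sharp, and the same holds for formal completions. We deduce Hartogs, Chow and Riemann existence theorems for pseudoconcave domains, with no assumption on their complements.
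\end{abstract}
\maketitle

\section{Introduction}
Let $X$ be a projective scheme over a field $k$. We study morphisms of ringed spaces
\[
c\colon \cX\to X
\]
of the following two kinds.
\begin{itemize}
\item[(an)] $k=\C$ and $\cX$ is an open subspace of $X_\an$.
\item[(for)] $\cX$ is the formal completion of $X$ along a closed subset $Y$.
\end{itemize}
The space $\cX$ cannot detect subvarieties that it does not meet. So we let $W$ run over the Zariski open subsets of $X$ that contain $c(\cX)$, and ask how close the comparison maps
\[
\varinjlim_W \HH^i(W,G)\to \HH^i(\cX,c^*G)
\qquad\text{and}\qquad
\varinjlim_W \Coh(W)\to\Coh(\cX)
\]
are to being invertible. Three groups of results bear on this question.

\subsection{Compact spaces}
If $\cX=X_\an$, both maps are invertible \cite{GAGA}. Hall \cite{Hall} showed that this theorem and its formal and non-archimedean relatives have a common proof, based on a right adjoint to $c^*$. His main inputs are that $c$ reaches every closed point and that all cohomology groups of coherent sheaves on $\cX$ are finite. The recent theorems of Clausen--Scholze \cite{CS} and Wang \cite{Wang} treat much larger categories of sheaves and more general bases, again for the analytification of a proper scheme.

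\subsection{Analytic extension}
Coherent sheaves satisfying a depth condition extend across analytic subsets of small dimension \cite{Trautmann,FG,Siu69}, and across holes that are swept out by suitably convex hypersurfaces \cite{Siu71}; see also \cite{ASW,FSW,Ivashkovich}. When such a result applies to $X_\an\setminus\cX$, the extended sheaf is algebraic by Serre's theorem. This requires control of the whole complement. From pseudoconcavity of $\cX$ alone one classically obtains algebraicity statements for functions and for embeddings \cite{Andreotti,AS}.

\subsection{Formal completion}
If $Y$ is an ample divisor, the question is answered by Grothendieck's Lefschetz theory \cite{SGA2}. In higher codimension there are theorems of Faltings, for ideals with few generators and for homogeneous $X$ \cite{Faltings79,Faltings81}. The Lefschetz theorems of \cite[\S6]{Hall} give full faithfulness for very general $c$, when a certain open subset of $X$ is quasi-affine. They do not give essential surjectivity.

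\subsection{Main results}
We will show that finiteness of roughly half of the cohomology is enough for a GAGA theorem. Nothing is required of the complement of $\cX$ or of the singularities of $X$.

In case (an), let $\HH^i_c$ denote cohomology with compact supports. In case (for), let $\HH^i_c(\cX,\cG)$ denote the hypercohomology of the derived torsion of $\cG$ along $Y$, so that $\HH^i_c(\cX,c^*G)=\HH^i_Y(X,G)$. Let $r$ be an integer. We call $\cX$ \emph{cohomologically $r$-concave} if
\[
\dim_k \HH^i_c(\cX,\cG)<\infty\qquad\text{for all $i>r$ and all $\cG\in\Coh(\cX)$.}
\]

Some condition on the sheaves is unavoidable, since the ideal of an infinite discrete set is not algebraic. For a finite module $M$ over a noetherian local ring $(A,\mathfrak m)$, let $K^j(M)$ be the Matlis dual of $\HH^j_{\mathfrak m}(M)$. It is a finite $\hat A$-module. We call a coherent sheaf $\cG$ \emph{$s$-saturated} if
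\[
\dim K^j(\cG_x)\le j-2\qquad\text{for all $j\le s$ and all closed points $x$,}
\]
where the zero module has dimension $-\infty$. These sheaves form a full subcategory $\Coh_s\subseteq\Coh$. In analytic terms, this is the gap sheaf condition $\cG=\cG^{[s-1]}$ used in \cite{Siu69}. A sheaf that satisfies $(S_2)$ and has support of pure dimension $>s$ is $s$-saturated (cf.\ \cite[Prop.~1.1.6]{HL}). If $s<0$, every coherent sheaf is $s$-saturated.

\begin{maintheorem}\label{MT:A}
Let $X$ be a projective scheme over a field, and let $c\colon\cX\to X$ be as in \emph{(an)} or \emph{(for)}. Assume that $\cX$ is cohomologically $r$-concave.
\begin{enumerate}
\item\label{A:coho} If $G\in\Coh(X)$ has depth $\ge e$ at every closed point of $c(\cX)$, then
\[
\varinjlim_W\HH^i(W,G)\to\HH^i(\cX,c^*G)
\]
is bijective for $i\le e-2r$ and injective for $i=e-2r+1$.
\item\label{A:equiv} The functor
\[
c^*\colon\varinjlim_W\Coh_{2r}(W)\to\Coh_{2r}(\cX)
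\]
is an equivalence of categories.
\end{enumerate}
\end{maintheorem}

For $\cX=X_\an$, the Cartan--Serre finiteness theorem allows us to take $r\ll0$, and we recover Serre's theorem. For every $r\ge1$, part \eqref{A:equiv} becomes false if $2r$ is replaced by $2r-1$ (Example \ref{E:sharp}). We also prove a necessary and sufficient condition for a single saturated sheaf to be algebraic (Theorem \ref{T:criterion}).

The main source of examples is Andreotti--Grauert theory \cite{AG}. Let $r\geq 1$. A complex space $\Omega$ is \emph{strongly $r$-concave} if it has a smooth function $\varphi\colon\Omega\to(0,\infty)$ with two properties. The sets $\{\varphi\ge\epsilon\}$ are compact for $\epsilon>0$. Outside a compact set, $\varphi$ is locally induced by a function on an open subset of some $\C^N$ whose Levi form has at least $N-r+1$ positive eigenvalues. For instance, a smoothly bounded domain in a compact $m$-dimensional manifold is strongly $r$-concave if the Levi form of its boundary has at least $m-r$ negative eigenvalues everywhere.

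\begin{maintheorem}\label{MT:B}
Let $X$ be a normal complex projective variety of dimension $m$. Let $\Omega\subseteq X_\an$ be a non-empty, strongly $r$-concave open subset, and assume that $m>2r$.
\begin{enumerate}
\item\label{B:refl} Every reflexive coherent sheaf on $\Omega$ is the restriction of a coherent algebraic sheaf on $X$. Morphisms between such sheaves are algebraic on a Zariski neighbourhood of $\Omega$.
\item\label{B:chow} Every closed analytic subset of $\Omega$ of pure dimension $>2r$ is the intersection of $\Omega$ with an algebraic subset of $X$.
\item\label{B:riemann} Every finite holomorphic map $\mathcal Z\to\Omega$, with $\mathcal Z$ normal of pure dimension $>2r$, is induced by a finite morphism to a Zariski neighbourhood of $\Omega$.
\item\label{B:loc} If $X$ is smooth, every local system of finite-dimensional complex vector spaces on $\Omega$ extends to a Zariski neighbourhood of $\Omega$.
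\end{enumerate}
\end{maintheorem}

In particular, let $\Omega$ be a smoothly bounded domain in a projective $m$-fold. If the Levi form of its boundary has more than $m/2$ negative eigenvalues at each point, then \emph{every holomorphic vector bundle on $\Omega$ is algebraic}.

We explain the proof for a vector bundle $\mathcal E$ when $X$ is smooth of dimension $m$. Following \cite{Hall}, we use the right adjoint $\rho$ of $c^*$ on quasi-coherent complexes. In Hall's setting $\rho\mathcal E$ is coherent. Here it is not, and we show instead that $\rho$ is nearly monoidal. By duality, the cohomology of bundles on $\cX$ is finite-dimensional below degree $m-r$. So below degree $2(m-r)$, every term in the K\"unneth formula for $\cX\times\cX$ has a finite-dimensional factor, and no completion is needed. Restricting to the diagonal costs $m$ degrees. Thus
\[
\rho\mathcal E^\vee\otimes\rho\mathcal E\to\rho(\mathcal E^\vee\otimes\mathcal E)
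\]
is an isomorphism in degrees $<m-2r$. If $m>2r$, the identity of $\mathcal E$ comes from the left side. It therefore factors through an algebraic perfect complex.

Generating sheaves by means of the diagonal goes back to Beilinson \cite{Beilinson}. The use of the diagonal in Lefschetz theory is familiar from Fulton--Hansen \cite{FH} and Faltings \cite{Faltings81}, and the range $m-2r$ is that of Barth's theorem \cite{Barth}.

\begin{remark}
We work over a field and do not treat non-archimedean spaces, so Theorem \ref{MT:A} does not contain all of \cite{Hall}. For special holes, such as analytic subsets of small dimension, the extension theorems above can give better bounds than $2r$. Finally, the ambient scheme is essential to our argument. We do not address whether an abstract pseudoconcave manifold is algebraic (cf.\ \cite[Question~1.1]{FLP}).
\end{remark}

\section{A K\"unneth formula}\label{S:kunneth}
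The following notation is in force until \S\ref{S:applications}.

\begin{setup}
Embed $X$ in $P=\PP^n_k$. In case (an), let $\cP=P_\an\setminus(X_\an\setminus\cX)$ and $\cP^2=\cP\times\cP$. In case (for), let $\cP$ and $\cP^2$ be the completions of $P$ along $Y$ and of $P\times P$ along $Y\times Y$. There are flat morphisms
\[
c\colon\cP\to P\qquad\text{and}\qquad c_2\colon\cP^2\to P\times P.
\]
Let $\Delta\colon P\to P\times P$ and $\delta\colon\cP\to\cP^2$ be the diagonals. In both cases,
\begin{equation}\label{eq:diag}
c_2^*\Delta_*\cO_P\simeq\delta_*\cO_\cP.
\end{equation}
We identify coherent sheaves on $\cX$ with coherent sheaves on $\cP$ that are killed by the ideal of $X$. This does not change $\HH^*_c$.

The sheaf $\cO_\cP$ is coherent. At a closed point $x$, its stalk is noetherian and has the same completion as $\cO_{P,x}$. So it is regular of dimension $n$, and bounded complexes with coherent cohomology on $\cP$ are perfect. Tensor products of complexes are derived. We write
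\[
D=\R\sHom(-,\cO)
\]
for duality on perfect complexes, on any of these spaces. It commutes with $c^*$.
\end{setup}

\begin{definition}
A sheaf $\cG\in\Coh(\cP)$ is \emph{$r$-finite} if $\HH^i_c(\cP,\cG(t))$ is finite-dimensional for all $i>r$ and $t\in\Z$.
\end{definition}

The next result is the only step in the proof of Theorem \ref{MT:A} that treats the two cases separately.

\begin{proposition}\label{P:kunneth}
Let $\cG,\cG'\in\Coh(\cP)$. Then $\HH^i_c(\cP,\cG)=0$ for $i>n$. If $\cG$ and $\cG'$ are $r$-finite, then the cone of the external product
\[
\R\Gamma(\cP,D\cG)\otimes_k\R\Gamma(\cP,D\cG')\to\R\Gamma(\cP^2,D\cG\boxtimes D\cG')
\]
belongs to $\D^{\ge2n-2r}(k)$.
\end{proposition}

In case (an) we need topological models for these complexes. The construction is in the spirit of \cite{Verdier}. For an open subset $U\subseteq\cP$, let $\cO_U$ be the extension by zero of $\cO_\cP|_U$. A polydisc will always mean a relatively compact coordinate polydisc.

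\begin{lemma}\label{L:resolution}
In case \emph{(an)}, every $\cG\in\Coh(\cP)$ has a left resolution $\cF^\bullet\to\cG$ whose terms are countable direct sums of sheaves $\cO_U$, with $U$ an open polydisc.
\end{lemma}
\begin{proof}
Fix a countable family of closed polydiscs $K\subseteq\cP$ that contains a fundamental system of neighbourhoods of each point. The rings $\cO(K)$ are noetherian \cite{Frisch}. Call an $\cO_\cP$-module $\mathcal M$ \emph{small} if each $\mathcal M(K)$ is countably generated over $\cO(K)$.

Coherent sheaves are small by Cartan's theorems. Submodules of small modules are small, because $\cO(K)$ is noetherian. Countable direct sums of small modules are small, because $K$ is compact. Hence every submodule of a countable direct sum of sheaves $\cO_U$ is small. If $\mathcal M$ is small, generators of the modules $\mathcal M(K)$ define a surjection onto $\mathcal M$ from a countable direct sum of sheaves $\cO_{K^\circ}$. Now pass to the kernel and repeat.
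\end{proof}

\begin{proof}[Proof of Proposition \ref{P:kunneth}]
Put $\omega=\cO(-n-1)$.

\emph{Case} (an). Choose $\cF^\bullet\to\cG$ as in Lemma \ref{L:resolution} and let $C=\Hom(\cF^\bullet,\cO_\cP)$. We have $\Ext^i(\cO_U,\cO_\cP)=\HH^i(U,\cO)=0$ for $i>0$, so $C$ represents $\R\Gamma(\cP,D\cG)$. Its terms are countable products of spaces $\cO(U)$, and so are nuclear Fr\'echet spaces. By the identity theorem, a morphism $\cO_V\to\bigoplus_\alpha\cO_{U_\alpha}$ has finitely many non-zero components. Each of these has $V\subseteq U_\alpha$ and is multiplication by a holomorphic function on $V$. Hence the differentials of $C$ are continuous.

For a polydisc $U$, the group $\HH^i_c(U,\omega)$ vanishes if $i\ne n$, and is the continuous dual $\cO(U)^*$ if $i=n$ \cite{SerreDuality}. This duality is compatible with inclusions of polydiscs and with multiplication by functions. Compactly supported cohomology commutes with direct sums and has finite cohomological dimension. Computing it with $\cF^\bullet\otimes\omega$ gives
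\[
\HH^{n-i}_c(\cP,\cG\otimes\omega)\simeq\HH^{-i}(C^*).
\]
The right side vanishes for $i<0$, which proves the first assertion. If $\cG$ is $r$-finite, it is finite-dimensional for $i<n-r$. By Lemma \ref{L:closed}, $\HH^i(C)$ is then finite-dimensional and $d^i$ has closed image, for all $i<n-r$.

Construct $\cF'^\bullet$ and $C'$ from $\cG'$ in the same way. The sheaves $\cO_U$ are flat and $\cO_U\boxtimes\cO_{U'}=\cO_{U\times U'}$. Since $D\cG\boxtimes D\cG'\simeq D(\cG\boxtimes\cG')$, the target of the external product is represented by $\Hom(\cF^\bullet\boxtimes\cF'^\bullet,\cO_{\cP^2})$. This complex is $C\hat\otimes C'$, because $\cO(U\times U')=\cO(U)\hat\otimes\cO(U')$ and $\hat\otimes$ commutes with products. The external product is the inclusion $C\otimes C'\to C\hat\otimes C'$, and Lemma \ref{L:tensor} applies.

\emph{Case} (for). Let $Y_j\subseteq P$ be the infinitesimal neighbourhoods of $Y$. For $\cA$ perfect on $\cP$, put $\cA_j=\cA\otimes\cO_{Y_j}$. Then $\R\Gamma(\cP,\cA)=\R\varprojlim_j\R\Gamma(Y_j,\cA_j)$. The groups $\HH^i(Y_j,\cA_j)$ are finite-dimensional, so
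\[
\HH^i(\cP,\cA)=\varprojlim_j\HH^i(Y_j,\cA_j).
\]
Take $\cA=D\cG$. By Serre duality on $P$, the space $\HH^i(Y_j,\cA_j)$ is dual to $\Ext^{n-i}_\cP(\cO_{Y_j},\cG\otimes\omega)$. The colimit of the latter spaces is $E^i=\HH^{n-i}_c(\cP,\cG\otimes\omega)$. Thus $\HH^i(\cP,D\cG)$ is the full linear dual $(E^i)^*$. In particular $E^i=0$ for $i<0$, which is the first assertion.

Define $E'^i$ from $\cG'$ in the same way. The schemes $Y_j\times Y_j$ are cofinal among the infinitesimal neighbourhoods of $Y\times Y$. By the K\"unneth formula on each of them, the external product in degree $l$ is the natural map
\[
\bigoplus_{i+i'=l}(E^i)^*\otimes_k(E'^{i'})^*\to\bigoplus_{i+i'=l}(E^i\otimes_kE'^{i'})^*.
\]
This map is always injective. If $l<2n-2r$, then in each summand $i<n-r$ or $i'<n-r$. So one factor is finite-dimensional, and the map is bijective.
\end{proof}

\section{Adjoints}\label{S:adjoints}
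We recall some formalism from \cite[\S4 and App.~A]{Hall}. The functor $c^*\colon\Dqc(P)\to\D(\cP)$ has a right adjoint
\[
\rho\colon\D(\cP)\to\Dqc(P),
\]
denoted $\R c_{\mathrm{qc},*}$ there. Let $\eta$ and $\epsilon$ be the unit and counit. By adjunction, $\R\Gamma(P,\rho\cA)=\R\Gamma(\cP,\cA)$. The morphism $\epsilon_\cA\otimes\epsilon_\cB$ is adjoint to a morphism
\[
\nu_{\cA,\cB}\colon\rho\cA\otimes\rho\cB\to\rho(\cA\otimes\cB).
\]
If $A\in\Dqc(P)$ is perfect, the projection morphism
\begin{equation}\label{eq:projection}
\pi_{A,\cB}=\nu_{c^*A,\cB}\circ(\eta_A\otimes1)\colon A\otimes\rho\cB\to\rho(c^*A\otimes\cB)
\end{equation}
is an isomorphism. It is adjoint to $1\otimes\epsilon_\cB$, and $\eta_A=\pi_{A,\cO}\circ(1\otimes\eta_\cO)$. The same statements hold for $c_2^*$ and its right adjoint $\rho_2$.

Let $j\colon W\subseteq P$ be an open subset containing $c(\cP)$. Then $c^*$ factors through $j^*$, so $\rho$ factors through $\R j_*$. Consequently,
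\begin{equation}\label{eq:W}
\R\Gamma(W,\rho\cA)=\R\Gamma(\cP,\cA).
\end{equation}

\begin{lemma}\label{L:twists}
Let $L$ be an ample line bundle on a projective $k$-scheme $T$, and let $M\in\Dqc(T)$. If $\R\Gamma(T,M\otimes L^t)\in\D^{\ge s}(k)$ for all $t\ge0$, then $M\in\Dqc^{\ge s}(T)$.
\end{lemma}
\begin{proof}
For $f\in\HH^0(T,L^a)$ with $a>0$, the open subset $T_f$ is affine, and
\[
\Gamma(T_f,\cH^i(M))=\HH^i(T_f,M)=\varinjlim_t\HH^i(T,M\otimes L^{at}).
\]
These open subsets cover $T$.
\end{proof}

For example, Lemma \ref{L:twists} and \eqref{eq:projection} give $\rho\cO_\cP\in\Dqc^{\ge0}(P)$. We can now prove that $\rho$ is monoidal in a range of degrees.

\begin{proposition}\label{P:monoidal}
Let $\cG\in\Coh(\cP)$ be $r$-finite. Let $\cK$ be a bounded complex on $\cP$ whose cohomology sheaves are coherent, $r$-finite, and zero in degrees $>h$. Then
\[
\cone(\nu_{D\cG,D\cK})\in\Dqc^{\ge n-2r-h}(P).
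\]
\end{proposition}
\begin{proof}
The complex $D\cK$ is an iterated extension of the complexes $D(\cH^j\cK)[j]$ with $j\le h$. So we may assume that $\cK$ is a sheaf and $h=0$. Put $\cA=D\cG$, $\cB=D\cK$ and $\cC=\cA\boxtimes\cB$. Let
\[
\kappa\colon\rho\cA\boxtimes\rho\cB\to\rho_2\cC
\]
be adjoint to $\epsilon_\cA\boxtimes\epsilon_\cB$. Twist $\kappa$ by $\cO(t,t)$ and apply $\R\Gamma(P\times P,-)$. By \eqref{eq:projection} and the K\"unneth formula for quasi-coherent complexes, the result is the external product
\[
\R\Gamma(\cP,\cA(t))\otimes_k\R\Gamma(\cP,\cB(t))\to\R\Gamma(\cP^2,\cA(t)\boxtimes\cB(t)).
\]
Proposition \ref{P:kunneth}, applied to $\cG(-t)$ and $\cK(-t)$, and Lemma \ref{L:twists} show that $\cone(\kappa)$ lies in degrees $\ge2n-2r$. The morphism $\Delta$ has tor-dimension $n$. Hence $\cone(\LL\Delta^*\kappa)$ lies in degrees $\ge n-2r$.

Next, let
\[
\beta\colon\LL\Delta^*\rho_2\cC\to\rho\,\LL\delta^*\cC=\rho(\cA\otimes\cB)
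\]
be adjoint to $\LL\delta^*\epsilon_\cC$. Both $\beta\circ\LL\Delta^*\kappa$ and $\nu_{\cA,\cB}$ are adjoint to $\epsilon_\cA\otimes\epsilon_\cB$, so they are equal. It remains to show that $\beta$ is an isomorphism, and we may check this after applying $\Delta_*$.

Passing to right adjoints in $c^*\LL\Delta^*=\LL\delta^*c_2^*$ gives $\Delta_*\rho=\rho_2\delta_*$. By \eqref{eq:diag}, we may therefore view $\Delta_*\beta$ as a morphism
\[
\Delta_*\cO_P\otimes\rho_2\cC\to\rho_2(\delta_*\cO_\cP\otimes\cC)=\rho_2(c_2^*\Delta_*\cO_P\otimes\cC).
\]
Its adjoint is $\delta_*\LL\delta^*\epsilon_\cC=1\otimes\epsilon_\cC$, so it is the projection morphism. This is an isomorphism, because $\Delta_*\cO_P$ is perfect.
\end{proof}

\section{Lefschetz theorems}\label{S:lefschetz}
For the comparison of cohomology, only the structure sheaf needs to be $r$-finite.

\begin{lemma}\label{L:algebraic-finite}
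If $\cO_\cX$ is $r$-finite, then $c^*F$ is $r$-finite for every $F\in\Coh(X)$.
\end{lemma}
\begin{proof}
Choose an exact sequence $0\to F'\to\cO_X(-t)^{\oplus N}\to F\to0$. If $i>r$ and $\HH^{i+1}_c(\cX,c^*F')$ is finite-dimensional, then so is $\HH^i_c(\cX,c^*F)$. Since $\HH^i_c$ vanishes for $i>n$, we conclude by descending induction on $i$, for all $F$ at once.
\end{proof}

\begin{theorem}\label{T:lefschetz}
Assume that $\cO_\cX$ is $r$-finite. Let $K$ be a perfect complex on $P$ whose cohomology sheaves are $\cO_X$-modules. Assume that $K_x$ lies in degrees $\le h$ for all $x\in c(\cP)$. Then
\[
\varinjlim_W\HH^i(W,DK)\to\HH^i(\cP,c^*DK)
\]
is bijective for $i\le n-2r-h$ and injective for $i=n-2r-h+1$. Here $W$ runs over the open subsets of $P$ containing $c(\cP)$.
\end{theorem}
\begin{proof}
Let $Q$ be the cone of $\eta_\cO\colon\cO_P\to\rho\cO_\cP$. It is bounded below, and $\cone(\eta_A)\simeq A\otimes Q$ for every perfect $A$. We first show that
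\begin{equation}\label{eq:stalk}
(DF\otimes Q)_x\in\D^{>n-2r}\qquad\text{for all $F\in\Coh(X)$ and $x\in c(\cP)$.}
\end{equation}
Put $A=DF$ and $B=D\cO_X$. By \eqref{eq:projection}, the composition
\[
A\otimes\rho c^*B\xrightarrow{\ \eta_A\otimes1\ }\rho c^*A\otimes\rho c^*B\xrightarrow{\ \nu\ }\rho(c^*A\otimes c^*B)
\]
is an isomorphism. Hence $A\otimes Q\otimes\rho c^*B\simeq\cone(\nu)[-1]$. This complex lies in degrees $>n-2r$, by Lemma \ref{L:algebraic-finite} and Proposition \ref{P:monoidal}.

Now apply the exact functor $c^*$. By the triangle identity, $c^*B$ is a direct summand of $c^*\rho c^*B$. So $c^*(A\otimes Q\otimes B)$ lies in degrees $>n-2r$. The maps on local rings are faithfully flat. Writing $N=(A\otimes Q)_x$, we obtain
\[
\R\Hom_{\cO_{P,x}}(\cO_{X,x},N)=N\otimes B_x\in\D^{>n-2r}.
\]
The complex $N=\R\Hom(F_x,Q_x)$ is bounded below, and its cohomology is killed by the ideal of $X$. If $l$ is the lowest degree in which $N$ has cohomology, then
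\[
\HH^l\R\Hom(\cO_{X,x},N)=\Hom(\cO_{X,x},\HH^l(N))=\HH^l(N)\neq0.
\]
Thus $l>n-2r$, which proves \eqref{eq:stalk}.

Let $M=DK\otimes Q$ and $s=n-2r-h$. Applying \eqref{eq:stalk} to the cohomology sheaves of $K$, we see that $\cH^j(M)_x=0$ for $j\le s$ and $x\in c(\cP)$. For such $j$, the quasi-coherent sheaf $\cH^j(M)$ is the filtered union of its coherent subsheaves, and each of these vanishes on some $W$. Cohomology commutes with filtered colimits, so $\varinjlim_W\HH^*(W,\cH^j(M))=0$. Since $M$ is bounded below,
\[
\varinjlim_W\HH^i(W,M)=0\qquad\text{for $i\le s$.}
\]
The theorem follows from the triangle $DK\to\rho c^*DK\to M$ and \eqref{eq:W}.
\end{proof}

The open subsets of $X$ containing $c(\cX)$ are exactly the intersections with $X$ of the open subsets of $P$ containing $c(\cP)$. We use the letter $W$ for both.

\begin{proof}[Proof of Theorem \ref{MT:A}\eqref{A:coho}]
Take $K=DG$, so that $DK=G$. Its cohomology sheaves $\sExt^j(G,\cO_P)$ are $\cO_X$-modules. By the Auslander--Buchsbaum formula, they vanish along $c(\cP)$ for $j>n-e$. Apply Theorem \ref{T:lefschetz} with $h=n-e$.
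\end{proof}

\section{GAGA}\label{S:gaga}
For a coherent sheaf $\cG$ on $P$ or on $\cP$, define
\[
T\cG=\tau^{<n-2r}D\cG\qquad\text{and}\qquad\cG^+=\cH^0(DT\cG).
\]
Dualizing $T\cG\to D\cG$ gives a natural morphism $\gamma\colon\cG\to DT\cG$. These constructions are $\cO$-linear functors and commute with $c^*$. In particular, if $\cG$ is killed by the ideal of $X$, then so are $\cG^+$ and the cohomology sheaves of $T\cG$.

\begin{lemma}\label{L:plus}
The complex $DT\cG$ lies in degrees $\ge0$. If $\cG$ is $2r$-saturated, then $\gamma$ induces an isomorphism $\cG\simeq\cG^+$.
\end{lemma}
\begin{proof}
We may work over the local ring at a closed point. It is regular of dimension $n$, so a finite module $M$ satisfies
\[
DM\in\D^{\ge n-\dim M}\qquad\text{and}\qquad\dim\Ext^{n-j}(M,\cO)\le j.
\]
Put $E_j=\Ext^{n-j}(\cG,\cO)$. Then $D(E_j)[n-j]$ lies in degrees $\ge j-\dim E_j\ge0$. The complex $DT\cG$ is an iterated extension of these complexes for $j>2r$, which gives the first claim.

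The fibre of $\gamma$ is an iterated extension of the same complexes for $j\le2r$. By local duality, $K^j(\cG)$ is the completion of $E_j$. So if $\cG$ is $2r$-saturated, the fibre lies in degrees $\ge2$. This gives the second claim.
\end{proof}

\begin{proposition}\label{P:ff}
Assume that $\cO_\cX$ is $r$-finite. For all $F,G\in\Coh(X)$, the natural map
\[
\varinjlim_W\Hom_W(F,G^+)\to\Hom_\cX(c^*F,c^*G^+)
\]
is bijective. If $c^*G$ is $2r$-saturated, the same holds with $G$ in place of $G^+$.
\end{proposition}
\begin{proof}
Let $K=F\otimes TG$. Its cohomology sheaves are $\cO_X$-modules and vanish in degrees $>n-2r-1$. Since $DTG$ lies in degrees $\ge0$,
\[
\Hom_W(F,G^+)=\Hom_W(F,DTG)=\HH^0(W,DK),
\]
and similarly on $\cP$. The first assertion is now a case of Theorem \ref{T:lefschetz}. If $c^*G$ is $2r$-saturated, then $G\to G^+$ is an isomorphism along $c(\cX)$ by Lemma \ref{L:plus}, and hence on some $W$.
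\end{proof}

We say that $\cG\in\Coh(\cX)$ is \emph{algebraic} if $\cG\simeq c^*G$ for some $G\in\Coh(X)$. It is enough to find $G$ on some $W$, because coherent sheaves extend from $W$ to $X$.

\begin{theorem}\label{T:criterion}
Assume that $\cO_\cX$ is $r$-finite, and let $\cG\in\Coh(\cX)$ be $2r$-saturated. The following are equivalent.
\begin{enumerate}
\item\label{C:alg} $\cG$ is algebraic.
\item\label{C:fin} $\cG$ is $r$-finite, and so are the sheaves $\sExt^j(\cG,\cO_\cP)$ for $j<n-2r$.
\end{enumerate}
\end{theorem}
\begin{proof}
Lemma \ref{L:algebraic-finite} shows that \eqref{C:alg} implies \eqref{C:fin}. Assume \eqref{C:fin}. Apply Proposition \ref{P:monoidal} with $\cK=T\cG$ and $h=n-2r-1$. The cone of
\[
\nu\colon\rho(D\cG)\otimes\rho(DT\cG)\to\rho(D\cG\otimes DT\cG)
\]
then lies in degrees $\ge1$, so $\HH^0(P,\nu)$ is surjective. Its target is
\[
\HH^0(\cP,D\cG\otimes DT\cG)=\Hom(\cG,DT\cG).
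\]
Hence $\gamma=\nu(\xi)$ for some $\xi\in\HH^0(P,\rho(D\cG)\otimes\rho(DT\cG))$.

The category $\Dqc(P)$ is compactly generated, so $\rho(DT\cG)$ is a filtered homotopy colimit of perfect complexes. The functor $\HH^0(P,\rho(D\cG)\otimes-)$ commutes with such colimits. Thus there are a perfect complex $A$, a morphism $v\colon A\to\rho(DT\cG)$ and a class
\[
\xi'\in\HH^0(P,\rho(D\cG)\otimes A)
\]
that maps to $\xi$. Applying $c^*$ and then $\epsilon\otimes1$ to $\xi'$ gives a section of $D\cG\otimes c^*A$, that is, a morphism $u\colon\cG\to c^*A$. Since $\nu$ is adjoint to $\epsilon\otimes\epsilon$, the composition
\[
\cG\xrightarrow{\ u\ }c^*A\xrightarrow{\ \epsilon\circ c^*v\ }DT\cG
\]
is $\gamma$. Take $\cH^0$. By Lemma \ref{L:plus}, $\cG$ is a direct summand of $c^*\cH^0(A)$.

Put $F=\sHom(\cO_X,\cH^0(A))\in\Coh(X)$. The functors $\sHom(\cO_X,-)$ and $(-)^+$ commute with $c^*$, and their counterparts on $\cP$ fix $\cG$. Therefore $\cG$ is the image of an idempotent endomorphism of $c^*F^+$. By Proposition \ref{P:ff}, this endomorphism comes from an idempotent endomorphism of $F^+|_W$ for some $W$. Its image $G$ satisfies $c^*G\simeq\cG$.
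\end{proof}

\begin{proof}[Proof of Theorem \ref{MT:A}\eqref{A:equiv}]
Let $G\in\Coh(X)$. For each $j\le2r$, take the irreducible components of dimension $>j-2$ of the support of $\sExt^{n-j}(G,\cO_P)$, and let $Z$ be the union of all of them. Then $G|_W$ is $2r$-saturated if and only if $W\cap Z=\emptyset$. Since $c$ induces isomorphisms on completed local rings at closed points, $c^*G$ is $2r$-saturated if and only if $c(\cX)\cap Z=\emptyset$. So $c^*G$ is $2r$-saturated exactly when $G$ is $2r$-saturated on some $W$.

By assumption, every coherent sheaf on $\cX$ is $r$-finite. Full faithfulness now follows from Proposition \ref{P:ff}, and essential surjectivity from Theorem \ref{T:criterion}.
\end{proof}

\section{Applications}\label{S:applications}
We use the following form of the Andreotti--Grauert finiteness theorem. It is proved in \cite{AK} and \cite{Ramis}; conventions for the index of concavity differ by one in parts of the literature.

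\begin{theorem}\label{T:AG}
If $\Omega$ is a strongly $r$-concave complex space and $\cG\in\Coh(\Omega)$, then $\HH^i_c(\Omega,\cG)$ is finite-dimensional for all $i>r$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{MT:B}]
By Theorem \ref{T:AG}, we may apply Theorem \ref{MT:A} to $\cX=\Omega$. A reflexive sheaf on $\Omega$ satisfies $(S_2)$, and its support is empty or of pure dimension $m>2r$. It is therefore $2r$-saturated, which proves \eqref{B:refl}.

Let $f\colon\mathcal Z\to\Omega$ be as in \eqref{B:riemann}. The sheaf $f_*\cO_{\mathcal Z}$ satisfies $(S_2)$ and has support of pure dimension $>2r$. So it is isomorphic to $c^*G$ for some $G\in\Coh(X)$. By Proposition \ref{P:ff}, its unit and multiplication come from morphisms of sheaves on some $W$. After shrinking $W$, these make $G$ a commutative algebra. Its spectrum is the required finite $W$-scheme.

For \eqref{B:chow}, apply \eqref{B:riemann} to the normalization of the analytic subset. Then take the closure in $X$ of the image of the resulting finite morphism.

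For \eqref{B:loc}, view the local system as a vector bundle with a flat connection. By \eqref{B:refl}, the bundle is $c^*E$, where $E$ is locally free on some $W$. A connection is an $\cO$-linear splitting of the projection $J^1(c^*E)\to c^*E$ from the bundle of $1$-jets, and $J^1(c^*E)=c^*J^1E$. So the connection is algebraic after shrinking $W$. Its curvature vanishes on $\Omega$, and hence on $W$. The horizontal sections on $W_\an$ give the extension.
\end{proof}

\begin{example}[Positive vector bundles]
Let $B$ be a projective manifold of dimension $d$, and let $V$ be the total space of a Griffiths positive bundle of rank $r$ on $B$. Away from the zero section, the Levi form of $|v|^{-2}$ is positive definite on the span of the horizontal and radial directions. This span has dimension $d+1$, so $V_\an$ is strongly $r$-concave. As $V$ is Zariski open in its projective completion, it is the smallest $W$. Thus, if $d>r$, algebraic and holomorphic vector bundles on $V$ form equivalent categories, and their cohomology agrees in degrees $\le d-r$. Here the complement is a divisor, so the removable singularity theorems of \cite{FG,Siu69} do not apply to it.
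\end{example}

\begin{example}[Formal completions]
Assume that $k$ has characteristic zero and that $Y\subseteq X$ is a regular embedding of codimension $r$ with ample normal bundle $N$. The derived torsion of $\cG\in\Coh(\cX)$ has an exhaustive increasing filtration with graded pieces
\[
(\cG\otimes^{\LL}_{\cO_\cX}\cO_Y)\otimes\mathrm{Sym}^jN\otimes\det N\,[-r].
\]
Their cohomology is finite-dimensional, and by ampleness it vanishes in degrees $>r$ for $j\gg0$. Hence $\cX$ is cohomologically $r$-concave. For $X$ smooth and $Y$ an ample divisor, Theorem \ref{MT:A} gives back the conditions $\mathrm{Lef}$ and $\mathrm{Leff}$ of \cite{SGA2}, in their usual ranges $\dim X\ge2$ and $\dim X\ge3$.
\end{example}

\begin{example}[Sharpness]\label{E:sharp}
Let $r\ge1$ and $X=\PP^r\times\PP^r$. Using the standard hermitian product on $\C^{r+1}$, put
\[
\varphi(x,y)=\frac{|\langle x,y\rangle|^2}{|x|^2|y|^2}\qquad\text{and}\qquad\Omega=\{\varphi>\tfrac12\}.
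\]
This is a neighbourhood of the diagonal, and the unitary group acts transitively on its boundary. In affine coordinates, consider the boundary point $x=0$, $y=(1,0,\dots,0)$. There the complex tangent space of the boundary is $\{(\xi,\zeta):\zeta_1=2\xi_1\}$, and the Levi form of $\log\varphi$ is
\[
-|\xi|^2+2\,\mathrm{Re}\langle\xi,\zeta\rangle-\tfrac14|\zeta_1|^2-\tfrac12\sum_{i>1}|\zeta_i|^2.
\]
On the $r$-dimensional subspace where $\zeta_1=2\xi_1$ and $\zeta_i=\xi_i$ for $i>1$, this equals $2|\xi_1|^2+\frac12\sum_{i>1}|\xi_i|^2$. So $\Omega$ is strongly $r$-concave.

The function $\langle x,y\rangle/|y|^2$ is a smooth trivialization of $\cO(1,-1)$ on $\Omega$. By the exponential sequence, there is a holomorphic line bundle $\mathcal L$ on $\Omega$ with $\mathcal L^{2}\simeq\cO(1,-1)$. It is $(2r-1)$-saturated, and we claim that it is not algebraic.

Every divisor of $X$ meets the diagonal, so $\mathrm{Pic}(W)=\mathrm{Pic}(X)=\Z^2$ for all $W$. By Theorem \ref{MT:A}\eqref{A:coho} with $e=2r$ and $i=0$, an algebraic line bundle that is trivial on $\Omega$ is trivial on some $W$. Hence $\mathrm{Pic}(X)\to\mathrm{Pic}(\Omega)$ is injective. Since $(1,-1)$ is not divisible by $2$, the claim follows. Thus $2r$ cannot be replaced by $2r-1$ in Theorem \ref{MT:A}\eqref{A:equiv}, and Theorem \ref{MT:B}\eqref{B:refl} fails when $m=2r$.

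The same argument shows that $\HH^1(\Omega,\cO)\ne0$. On the other hand, every subvariety of dimension $\ge r$ meets the diagonal. If $r\ge2$, then $X\setminus W$ has codimension at least $3$, and so $\HH^1(W,\cO)=0$. Hence the range in Theorem \ref{MT:A}\eqref{A:coho} is sharp as well.
\end{example}

\appendix
\section{Two lemmas for Fr\'echet spaces}
In this appendix, complexes are bounded below, their terms are nuclear Fr\'echet spaces, and their differentials are continuous. We write $C^*$ for the continuous dual of $C$. The first lemma is a standard part of duality theory (cf.\ \cite{SerreDuality}).

\begin{lemma}\label{L:closed}
Assume that $\HH^{-i}(C^*)$ is finite-dimensional for all $i<a$. Then, for all $i<a$, the differential $d^i\colon C^i\to C^{i+1}$ has closed image and $\HH^i(C)$ is finite-dimensional.
\end{lemma}
\begin{proof}
The strong duals of the $C^i$ are DFS spaces, as are their closed subspaces. The open mapping theorem holds for such spaces. Let $i<a$. The image of $(d^i)^*$ has finite codimension in the closed subspace $\ker\,(d^{i-1})^*$, so it is strongly closed. By reflexivity it is weak-$*$ closed. The closed range theorem now shows that $d^i$ has closed image. The same is true of $d^{i-1}$. Hence $\HH^i(C)$ is a Fr\'echet space with continuous dual $\HH^{-i}(C^*)$, and it is finite-dimensional by Hahn--Banach.
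\end{proof}

\begin{lemma}\label{L:tensor}
Let $C$ and $C'$ be complexes. Assume that each has finite-dimensional cohomology in degrees $<a$, and that in each of them $d^{a-1}$ has closed image. Then the cone of $C\otimes C'\to C\hat\otimes C'$ belongs to $\D^{\ge2a}(\C)$.
\end{lemma}
\begin{proof}
For nuclear Fr\'echet spaces $V$ and $V'$, the map $V\otimes V'\to V\hat\otimes V'$ is injective. Let $\Phi(V,V')$ be its cokernel, as an abstract vector space. It vanishes if $V$ or $V'$ is finite-dimensional. The functor $\hat\otimes$ preserves short exact sequences of nuclear Fr\'echet spaces in each variable \cite[Ch.~IX, \S5]{Demailly}, so $\Phi$ does too. The cone in question is quasi-isomorphic to the total complex $\Phi(C,C')$.

Consider the closed subcomplex
\[
C_1=(\cdots\to C^{a-2}\to C^{a-1}\to\im d^{a-1}\to0)\subseteq C.
\]
Its total cohomology is finite-dimensional. Choosing representatives, we find a finite-dimensional subcomplex $C_0\subseteq C_1$ such that $C_1/C_0$ is exact. An exact complex breaks up into short exact sequences of nuclear Fr\'echet spaces. Hence $\Phi(C_1,C')=\Phi(C_1/C_0,C')$ is acyclic, and $\Phi(C,C')\to\Phi(C/C_1,C')$ is a quasi-isomorphism.

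Arguing in the same way in the second variable, we find that $\Phi(C,C')$ is quasi-isomorphic to $\Phi(C/C_1,C'/C_1')$. Both $C/C_1$ and $C'/C_1'$ have terms only in degrees $\ge a$, and the lemma follows.
\end{proof}

\end{document}
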